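\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\F}{\mathbb F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cX}{\mathcal X}
\newcommand{\sm}{\setminus}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{Invariant contractions: graph isomorphism is\\ fixed-parameter tractable in rank-width}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Graphs of bounded rank-width, or equivalently of bounded clique-width, are those with a contraction sequence whose red components have bounded size. Dynamic programming along such a sequence solves many problems in fixed-parameter time. It does not directly solve isomorphism, which requires contracting two graphs in matching ways. The best known running time for isomorphism of $n$-vertex graphs of rank-width $k$ was $n^{O(k)}$.

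We compute a canonical form in time $f(k)\,n^4$. Hence graph isomorphism is fixed-parameter tractable in rank-width, clique-width, and component twin-width. This answers a question of Grohe and Neuen, and extends the tractability result of Lokshtanov, Pilipczuk, Pilipczuk, and Saurabh for tree-width.

The algorithm rests on an isomorphism-invariant decomposition along cuts of rank at most $k$. At each node, either a bounded number of labels determines all adjacencies between the branches, or the branches come with linearly many path-like arrangements of bounded width. The same method shows that equivalence of linear codes over a fixed finite field, and so isomorphism of binary matroids, is fixed-parameter tractable in branch-width.
\end{abstract}

\section{Introduction}\label{sec:intro}

A \emph{trigraph} has black edges and red edges. Every vertex partition of a graph defines a trigraph on its parts: two parts are joined in black if all pairs between them are adjacent, and in red if some but not all are. A \emph{contraction sequence} starts from the partition into singletons and merges two parts at a time until one is left. \emph{Twin-width}~\cite{tww1} is the least bound on the red degrees that such a sequence can achieve. Bounding the size of the red components instead gives the \emph{component twin-width}.

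Bonnet, Kim, Reinald, and Thomassé~\cite{tww6} proved that component twin-width and rank-width are bounded by functions of each other. The same holds for rank-width and clique-width~\cite{OS}. They used this to recast the algorithms for these classes as dynamic programming along a contraction sequence. That covers every problem expressible in monadic second-order logic (MSO)~\cite{CMR}.

Graph isomorphism escapes this scheme. Any good sequence will do for evaluating a formula, but to compare two graphs one needs sequences that correspond under an unknown isomorphism. Grohe and Schweitzer~\cite{GS} gave the first polynomial-time algorithm for graphs of fixed rank-width $k$, using tangles and permutation groups. Grohe and Neuen~\cite{GN} lowered the running time to $n^{O(k)}$ by bounding the Weisfeiler--Leman dimension, and asked whether the problem is fixed-parameter tractable. It is so for tree-width, and more generally for graphs excluding a minor, by results of Lokshtanov, Pilipczuk, Pilipczuk, and Saurabh~\cite{LPPS1,LPPS2}. To our knowledge, the question for rank-width has remained open. We answer it.

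\begin{theorem}\label{thm:main}
There is a computable function $f$ and an algorithm that computes a canonical form of any vertex-colored $n$-vertex graph of rank-width $k$ in time $f(k)\,n^4$. In particular, graph isomorphism is fixed-parameter tractable in each of rank-width, clique-width, and component twin-width.
\end{theorem}

Bounding only the red degree does not help. Long subdivisions of arbitrary graphs have twin-width at most~4~\cite{BBD}, so isomorphism is as hard there as in general; see also~\cite{HLPR}.

Theorem~\ref{thm:main} comes from a structural result. Consider a tree whose leaves are the vertices of $G$. An edge of the tree displays a cut of $G$. An inner node displays a partition of $V(G)$, whose parts we call its \emph{branches}. A \emph{frame} of the node is, roughly, a labeling of the vertices that determines all adjacencies between different branches. A \emph{$(c,k)$-layering} arranges the branches into consecutive layers of at most $c$ branches, so that each prefix of layers has cut-rank at most $k$. Section~\ref{sec:prelim} has the exact definitions.

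\begin{theorem}\label{thm:tree}
There are computable functions $c$ and $f$ with the following property. Given $k\geq1$ and a graph $G$ of rank-width at most $k$ on $n\geq3$ vertices, one can compute in time $f(k)\,n^4$ a tree with leaf set $V(G)$ and no node of degree~2, all of whose edges display cuts of rank at most $k$. Each inner node is equipped with either
\begin{itemize}
\item a frame with at most $c(k)$ classes, or
\item a non-empty set of at most $c(k)\,d$ many $(c(k),k)$-layerings, where $d$ is its degree.
\end{itemize}
The tree, the frames, and the sets of layerings are isomorphism-invariant.
\end{theorem}

Cliques need the first kind of node, and cycles of prime length need the second. The theorem resembles the decomposition theory of Cunningham and Edmonds~\cite{CE}, which treats cuts of one small order. Decompositions of bounded width can also be produced by MSO transductions, as shown by Bojańczyk, Grohe, and Pilipczuk~\cite{BGP} for linear clique-width and by Siebertz~\cite{Sie} for clique-width. A transduction may guess vertex sets, however, so its output need not be invariant.

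Let us outline the proof. We start from a star and repeatedly split nodes of large degree. It is enough to find \emph{some} invariant way of splitting such a node without raising the branch-width. Let $j$ be the least order of a cut with many branches on both sides, where the meaning of ``many'' grows quickly with $j$. Cuts of order $j$ can be uncrossed whenever the relevant corner is not too small, and splitting along them preserves the bound on the branch-width. There are three cases.
\begin{enumerate}
\item There are many small disjoint sets all of whose unions have order at most $j$. Many of them are then interchangeable. Taking the size bound on these sets as small as possible makes them pairwise disjoint, and we split them off.
\item No set of moderate size has order $j$. Then the minimal large sets of order $j$ are pairwise disjoint, and we split them off.
\item Otherwise we link two moderate sets of order $j$ when they overlap substantially. The connected components yield disjoint sets to split off, unless a single component covers nearly everything. In that event, a breadth-first search from any moderate set gives a layering.
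\end{enumerate}

Several ingredients are classical. Connectivity up to sides of bounded size was used by Geelen, Gerards, Robertson, and Whittle~\cite{GGRW}. The preservation of branch-width is a theorem of Hliněný and Oum~\cite{HO}, which goes back to Robertson and Seymour~\cite{RS}. Our two kinds of nodes echo the anemones and daisies of matroid connectivity~\cite{OSW,CW}. Testing isomorphism by successive invariant reductions is the strategy of Hopcroft and Wong~\cite{HW} for planar graphs. What is new is the case analysis above, which finds an invariant reduction at every order.

That analysis uses little about graphs, and it also applies to linear codes.

\begin{theorem}\label{thm:codes}
Over a fixed finite field, permutation equivalence of linear codes of length $n$ and branch-width $k$ can be decided in time $f(k)\,n^{O(1)}$, with $f$ computable and an absolute exponent. The same holds for isomorphism of binary matroids given by matrices.
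\end{theorem}

\paragraph*{Organization of the paper.}
Section~\ref{sec:prelim} fixes the notation and states the results that we use. Section~\ref{sec:red} proves the reduction lemma. Section~\ref{sec:canon} derives Theorems~\ref{thm:tree} and~\ref{thm:main}. Section~\ref{sec:codes} proves Theorem~\ref{thm:codes}.

\section{Preliminaries}\label{sec:prelim}

Graphs are finite and simple, and $[n]=\{1,\dots,n\}$. The vertices of an $n$-vertex graph may carry colors from $[n]$, which isomorphisms must preserve. An object computed from an input is \emph{invariant} if every isomorphism between two inputs maps the object computed for the first to the object computed for the second. A \emph{canonical form} assigns to $G$ an isomorphic graph on $[n]$, the same one for isomorphic inputs. The letter $f$ denotes computable functions that may change between statements.

\subsection{Branch decompositions}

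A \emph{connectivity function} on a finite set $E$ is a map $\lambda:2^E\to\mathbb N$ with $\lambda(\emptyset)=0$, $\lambda(X)=\lambda(E\sm X)$, and
\begin{equation}\label{eq:sub}
\lambda(X\cap Y)+\lambda(X\cup Y)\leq\lambda(X)+\lambda(Y).
\end{equation}
Replacing $Y$ by its complement gives
\begin{equation}\label{eq:pos}
\lambda(X\sm Y)+\lambda(Y\sm X)\leq\lambda(X)+\lambda(Y).
\end{equation}
We call $\lambda(X)$ the \emph{order} of $X$, and we call $X$ and $E\sm X$ its \emph{sides}.

The \emph{branch-width} of $\lambda$ is the least $k$ for which some subcubic tree with leaf set $E$ displays only sets of order at most $k$ at its edges. If $|E|\geq2$, one of these sets has both sides of size at least $|E|/3$.

The \emph{cut-rank} $\rho(X)$ of $X\subseteq V(G)$ is the rank over $\F_2$ of the adjacency matrix between $X$ and $V(G)\sm X$. It is a connectivity function, and its branch-width is the \emph{rank-width} of $G$~\cite{OS}. The rank-width $k$ and an optimal tree can be computed in time $f(k)\,n^3$~\cite{HO}.

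Let $\cX$ be a family of pairwise disjoint non-empty subsets of $E$. We write $E/\cX$ for the set obtained by merging each member of $\cX$ into one element, and $E/X$ for $E/\{X\}$. It inherits a connectivity function from $E$. A set $X$ is \emph{titanic} if, whenever $X$ is the disjoint union of three possibly empty sets, one of the three has order at least $\lambda(X)$.

\begin{theorem}[Hliněný and Oum~\cite{HO}]\label{thm:titanic}
If $E$ has branch-width at most $k$ and every member of $\cX$ is titanic and has order at most $k$, then $E/\cX$ has branch-width at most $k$.
\end{theorem}

A \emph{$(c,k)$-layering} of $E$ is an ordered partition $(L_1,\dots,L_p)$ of $E$ such that $|L_i|\leq c$ and $\lambda(L_1\cup\dots\cup L_i)\leq k$ for all $i$.

\subsection{Partitions, ports, and frames}

The \emph{ports} of $X\subseteq V(G)$ are the classes of vertices of $X$ with the same neighbors outside $X$. There are at most $2^{\rho(X)}$ of them. If $X$ and $Y$ are disjoint, a port of $X$ and a port of $Y$ are completely adjacent or completely non-adjacent.

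Let $Y_1,\dots,Y_p$ be disjoint vertex sets with union $X$. A \emph{frame} for them is a partition of $X$ into \emph{classes} such that:
\begin{itemize}
\item[(F1)] each class is contained in a port of $X$;
\item[(F2)] each port of each $Y_i$ is contained in a class;
\item[(F3)] the adjacency of two vertices from different sets $Y_i$ depends only on their classes.
\end{itemize}
The ports of all the $Y_i$ form the \emph{trivial frame}. By (F3), a frame for $Y_1,\dots,Y_p$ restricts to a frame for $Y_1,\dots,Y_{p-1}$. A frame of a tree node is a frame for its branches.

Now let $E$ be a partition of $V(G)$ whose parts have cut-rank at most $k$. It carries the connectivity function $\lambda(X)=\rho(\bigcup X)$. Contracting each port of each part gives a trigraph whose red edges stay inside the parts. We record the remaining edges in the \emph{port graph} $H$. Its vertices are the parts of $E$ and their ports, in two different colors. A part is adjacent to its own ports. Two ports are adjacent if they belong to different parts and are completely adjacent in $G$.

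Then $\lambda(X)$ is the rank of the adjacency matrix of $H$ between the ports of the parts in $X$ and the other ports. If $E$ has branch-width at most $k$, then $H$ has rank-width at most $2^k+1$: replace each leaf of an optimal tree by a subtree holding the part and its ports.

\subsection{Listing definable sets, and sunflowers}

\begin{lemma}\label{lem:mso}
Let $\varphi(X)$ be an MSO formula and $H$ an $h$-vertex graph of rank-width at most $w$, colored with the colors mentioned in $\varphi$. In time $f(\varphi,w)\,h^3$ one can decide whether some set satisfies $\varphi$. If $z$ sets do, they can be listed in time $f(\varphi,w)(h^3+zh^2)$.
\end{lemma}

\begin{proof}
Compute a clique-width expression of bounded width~\cite{HO,OS}. By~\cite{CMR}, one can then decide in linear time whether some solution contains one prescribed vertex set and avoids another. Branch on the vertices one by one, and use this test to discard the branches without a solution.
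\end{proof}

A \emph{sunflower} is a family of distinct sets $Z\cup Q_1,\dots,Z\cup Q_p$ where $Z,Q_1,\dots,Q_p$ are pairwise disjoint. At most one $Q_i$ is empty. By Erdős and Rado~\cite{ER}, there is a computable function $\operatorname{sf}$ such that any family of more than $\operatorname{sf}(r,p)$ sets of size at most $r$ contains a sunflower with $p$ members.

\section{Invariant reductions}\label{sec:red}

In this section $k\geq1$, and $E$ is a partition of $V(G)$ of branch-width at most $k$. We write $\lambda$ for its connectivity function and $H$ for its port graph. Sizes of subsets of $E$ count parts. For $P\subseteq E$, the \emph{ports in $P$} are the ports of the parts belonging to $P$.

\subsection{Twins}

Let $P,Q\subseteq E$ be disjoint and non-empty. A \emph{swap} of $P$ and $Q$ is an automorphism of $H$ that is its own inverse, exchanges $P$ and $Q$, and fixes all other parts and all their ports. If there is one, $P$ and $Q$ are \emph{twins}. We use two immediate properties.
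\begin{itemize}
\item[(S1)] A swap of $P$ and $Q$ induces a permutation of $E$ that preserves $\lambda$, exchanges $P$ and $Q$, and fixes the other elements.
\item[(S2)] If $P,Q,R$ are pairwise disjoint and $Q$ is a twin of both $P$ and $R$, then $P$ and $R$ are twins. Indeed, conjugate one swap by the other.
\end{itemize}

\begin{lemma}\label{lem:twins}
There is a computable function $\tau$ with the following property. Any family of $\tau(k,r,a)$ pairwise disjoint non-empty subsets of $E$ of size at most $r$, all of whose unions have order at most $k$, contains $a$ pairwise twins.
\end{lemma}

\begin{proof}
Number the at most $r2^k$ ports in each member. By the pigeonhole principle and Ramsey's theorem, we can pass to an arbitrarily large subfamily $P_1,P_2,\dots$ with two properties. First, the subgraphs of $H$ on the $P_i$ and their ports are isomorphic by maps that respect the numbering. Second, for $i<i'$, the adjacency between port $\alpha$ in $P_i$ and port $\beta$ in $P_{i'}$ is a value $M(\alpha,\beta)$ independent of $i$ and $i'$.

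Suppose that $M(\alpha,\beta)\neq M(\beta,\alpha)$. Take as rows the ports $\alpha$ in $P_1,P_3,\dots,P_{2k+3}$, and as columns the ports $\beta$ in $P_2,P_4,\dots,P_{2k+4}$. This matrix has one value on and above the diagonal, and another value below it. Subtracting a constant matrix makes it triangular and invertible, so its rank is at least $k+1$. This contradicts the bound on the order of $P_1\cup P_3\cup\dots\cup P_{2k+3}$. Hence $M$ is symmetric.

The union $W$ of the subfamily has order at most $k$, so the ports in $W$ have at most $2^k$ different neighborhoods among the ports in $E\sm W$. Choose $a$ members in which equally numbered ports have the same such neighborhood. For any two of them, the isomorphism that respects the numbering, together with its inverse, is a swap.
\end{proof}

\begin{lemma}\label{lem:frame}
Let $P_1,\dots,P_m$ be pairwise twins, with $m\geq4$. Let $B_i=\bigcup P_i$ for $i\in[m]$, and let $B_0$ be the possibly empty set of remaining vertices. If all the $B_i$ have cut-rank at most $k$, then $B_0,\dots,B_m$ have a frame with at most $2^{k+1}$ classes, determined invariantly by $G$ and $\{B_1,\dots,B_m\}$.
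\end{lemma}

\begin{proof}
For $u\in B_i$ and $v\in B_{i'}$, with $i,i'\in[m]$ possibly equal, write $u\approx v$ if $u$ and $v$ have the same neighbors outside $B_i\cup B_{i'}$. If $h,h'\in[m]\sm\{i,i'\}$ are distinct, a swap of $P_h$ and $P_{h'}$ fixes the ports containing $u$ and $v$. So $u$ and $v$ have the same neighbors in $B_h$ exactly when they do in $B_{h'}$. Thus $u\approx v$ can be tested on $B_0\cup B_h$, for any one $h\in[m]\sm\{i,i'\}$. As $m\geq4$, a single $h$ serves for any three vertices, and $\approx$ is an equivalence relation.

Inside each $B_i$ with $i\geq1$, its classes are the ports of $B_i$. Swaps between the $P_i$ map every port of $H$ outside $B_0$ into its own class. Hence every class meets $B_1$, and there are at most $2^k$ classes. Add the ports of $B_0$ as further classes.

Conditions (F1) and (F2) are clear, and so is (F3) for pairs meeting $B_0$. Now take $u\in B_i$ and $v\in B_{i'}$ with distinct $i,i'\in[m]$. Some product of swaps maps $(P_i,P_{i'})$ to $(P_1,P_2)$, and it preserves adjacency and classes. So $u$ and $v$ are adjacent exactly when the port of $B_1$ in the class of $u$ is adjacent to the port of $B_2$ in the class of $v$.
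\end{proof}

We can now state the reduction lemma. Its proof takes up the rest of the section.

\begin{lemma}\label{lem:red}
There are numbers $N$ and $b$, computable from $k$, such that if $|E|>N$, then one of the following can be computed invariantly from $(G,E)$ in time $f(k)\,n^3$.
\begin{itemize}
\item[(a)] A non-empty family $\cX$ of pairwise disjoint sets of order at most $k$, each with both sides of size at least~2, such that $E/\cX$ and all $E/(E\sm X)$ with $X\in\cX$ have branch-width at most $k$.
\item[(b)] A non-empty family of pairwise disjoint sets of size less than $N$, divided into groups. Each group consists of at least four pairwise twins, and all unions within a group have order at most $k$. Merging the union of each group into one element turns $E$ into a set of size at most $N$ or of branch-width at most $k$.
\item[(c)] A non-empty set of at most $b|E|$ many $(b,k)$-layerings of $E$.
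\end{itemize}
\end{lemma}

\subsection{The least order of a large cut}

We define thresholds $s_0<s_1<\dots<s_{k+1}$, starting with $s_0=1$. Given $s=s_j$, put $g_0=1$ and, for $r\geq1$,
\[
a_r=g_{r-1}+3r(s+1),\qquad m_r=\tau(k,r,a_r),\qquad g_r=\operatorname{sf}(r,m_r+s+2).
\]
Then put
\[
t=s\,g_s+3s,\qquad s_{j+1}=2t.
\]
Let $N=3s_{k+1}$, and suppose that $|E|>N$. Some set of order at most $k$ has both sides larger than $s_{k+1}$. Let $j\in\{0,\dots,k\}$ be least such that some set of order at most $j$ has both sides larger than $s_{j+1}$. From now on $s,t,a_r,m_r,g_r$ are the numbers attached to this $j$. Note that $|E|>4t$.

Call a set \emph{tight} if it has order at most $j$, and \emph{wide} if both of its sides are larger than $s$. By the choice of $j$, wide sets have order at least $j$. For tight sets $X$ and $Y$, inequalities \eqref{eq:sub} and \eqref{eq:pos} give:
\begin{itemize}
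\item[(U1)] if $X\cap Y$ is wide, then $X\cup Y$ is tight;
\item[(U2)] if $X\cup Y$ is wide, then $X\cap Y$ is tight;
\item[(U3)] if $Y\sm X$ is wide, then $X\sm Y$ is tight.
\end{itemize}
If $|X|>3s$ and $|E\sm X|>s$, every partition of $X$ into three sets has a wide member. Hence:
\begin{itemize}
\item[(U4)] a tight set $X$ with $|X|>3s$ and $|E\sm X|>s$ is titanic.
\end{itemize}
By (U4) and Theorem~\ref{thm:titanic}, \emph{any non-empty family of pairwise disjoint tight sets, each with both sides larger than $3s$, satisfies outcome~(a).}

An \emph{$r$-swarm} is a family of pairwise disjoint non-empty sets of size at most $r$, all of whose unions are tight. Call $r\geq1$ \emph{crowded} if there is an $r$-swarm with $m_r$ members.

\begin{lemma}\label{lem:few}
Suppose that $r\geq1$ is not crowded, and let $U\subseteq E$.
\begin{itemize}
\item[(i)] If $|U|>s$, then at most $g_r$ tight sets arise from $U$ by adding at most $r$ elements.
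\item[(ii)] If $|E\sm U|>s$, then at most $g_r$ tight sets arise from $U$ by removing at most $r$ elements.
\end{itemize}
\end{lemma}

\begin{proof}
Item (ii) is item (i) for the complement. If (i) fails, the added sets contain a sunflower $Z\cup Q_1,\dots,Z\cup Q_{m_r+s+1}$ with all $Q_i$ non-empty. Put $W=U\cup Z$, and write $Q_I=\bigcup_{i\in I}Q_i$. The set $W$ is wide, and each $W\cup Q_i$ is tight. By (U1), $W\cup Q_I$ is tight for every non-empty $I$.

Let $J$ consist of the last $s+1$ indices. The set $Q_J$ is wide, since it avoids $U$. For non-empty $I\subseteq[m_r]$, apply (U3) to $W\cup Q_I$ and $W\cup Q_J$. It shows that $Q_I$ is tight. So $Q_1,\dots,Q_{m_r}$ is an $r$-swarm, a contradiction.
\end{proof}

\subsection{When there is a large swarm}\label{sec:swarm}

Suppose that some $r\leq2t$ is crowded, and take the least one. A \emph{flock} is an $r$-swarm consisting of $a_r$ pairwise twins, and a \emph{clone} is a member of a flock. Clones exist by Lemma~\ref{lem:twins}.

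\begin{claim}\label{clm:disjoint}
Distinct clones are disjoint.
\end{claim}

\begin{proof}
Let $P\neq Q$ be clones with $R=P\cap Q\neq\emptyset$. Then $1\leq|R|\leq r-1$. In a flock containing $Q$, at most $r$ members meet $P$. Let $B$ be the union of $s+1$ members that do not. Then $B\cup Q$ is tight and has size at most $r(s+2)$.

In a flock containing $P$, at least $a_r-r(s+2)>g_{r-1}$ members $P'$ avoid $B\cup Q$. For each of them, a swap of $P$ and $P'$ maps $B\cup Q$ to a tight set
\[
B\cup(Q\sm P)\cup R',\qquad\text{where } R'\subseteq P' \text{ and } |R'|=|R|.
\]
These sets are distinct, and each arises from $B\cup(Q\sm P)$ by adding at most $r-1$ elements. Since $|B|>s$ and $r-1$ is not crowded, this contradicts Lemma~\ref{lem:few}(i).
\end{proof}

By Claim~\ref{clm:disjoint} and (S2), being equal or twins is an equivalence relation on clones. We check outcome~(b), with its classes as the groups. Clones have size at most $2t<N$. A group $\cK$ contains a flock, so it has at least $a_r\geq3s+3\geq6$ members.

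Swaps generate all permutations of $\cK$. By (S1), the order of a union of members of $\cK$ therefore depends only on their number. So all unions of at most $a_r$ members are tight. For a larger subfamily, let $C$ be the union of $s+1$ of its members. Then $C$ is wide, and $C\cup P$ is tight for each further member $P$. Repeated use of (U1) shows that the union of the subfamily is tight.

In particular each set $K=\bigcup\cK$ is tight and larger than $3s$. If $|E\sm K|>s$ for all groups, then all these sets are titanic by (U4), and merging them keeps the branch-width at most $k$. Otherwise there is only one group, and merging it leaves at most $s+1\leq N$ elements. This gives outcome~(b).

\subsection{When there is no large swarm}\label{sec:beads}

Now suppose that no $r\leq2t$ is crowded. A \emph{bead} is a tight set $X$ with $t<|X|\leq2t$. As $|E|>4t$, every subset of a bead with more than $s$ elements is wide.

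\begin{claim}\label{clm:nobead}
Let $\cX$ consist of the inclusion-minimal sets among the tight sets with both sides larger than $t$. If there is no bead, then $\cX$ satisfies outcome~(a).
\end{claim}

\begin{proof}
The family is non-empty by the choice of $j$. Its members have both sides larger than $2t$, because neither side is a bead. It remains to show that distinct $X,Y\in\cX$ are disjoint.

We first show that $|X\sm Y|>t$. If $X\cup Y$ is wide, then $X\cap Y$ is a tight proper subset of $X$ by (U2). By minimality it has size at most $t$, so $|X\sm Y|>t$. If $X\cup Y$ is not wide, it misses at most $s$ elements, and $|X\sm Y|\geq|E\sm Y|-s>t$.

Likewise $|Y\sm X|>t$, so $Y\sm X$ is wide. By (U3), $X\sm Y$ is tight, and both of its sides are larger than $t$. Minimality gives $X\sm Y=X$.
\end{proof}

Assume from now on that beads exist. The \emph{bead graph} joins two distinct beads if they share more than $s$ elements. An element of a bead $X$ is \emph{private to $X$} if every other bead containing it is adjacent to $X$.

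\begin{claim}\label{clm:private}
Every bead has more than $3s$ private elements. There are at most $2^{2t}g_{2t}|E|$ beads.
\end{claim}

\begin{proof}
Let $Y\neq X$ be a bead that is not adjacent to $X$. Then $Y\sm X$ is wide, so $X\sm Y$ is tight by (U3). It arises from $X$ by removing at most $s$ elements. By Lemma~\ref{lem:few}(ii), there are at most $g_s$ possibilities for $X\cap Y$. Hence more than $t-s\,g_s=3s$ elements of $X$ are private.

Take a maximal independent set of the bead graph. Each of its members has an element that lies in no other member, so it has at most $|E|$ members. Every bead contains $s+1$ elements of one of them. A member has at most $2^{2t}$ subsets of size $s+1$, and each lies in at most $g_{2t}$ beads by Lemma~\ref{lem:few}(i).
\end{proof}

The union of a connected set of beads is tight. Indeed, add the beads one at a time, each adjacent to an earlier one. Each new bead meets the current union in a wide set, and (U1) applies.

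For a component $D$ of the bead graph, let $U_D$ be the union of its beads. Let $U_D^\circ$ be obtained from $U_D$ by removing all elements of the beads outside $D$.

\begin{claim}\label{clm:core}
The sets $U_D^\circ$ are pairwise disjoint, tight, and larger than $3s$.
\end{claim}

\begin{proof}
They are disjoint by definition, and $U_D^\circ$ contains the private elements of every bead in $D$. To see that it is tight, start from $U_D$ and remove the beads $Y\notin D$ one at a time. If $U\subseteq U_D$ is the current tight set, then $Y\sm U$ contains the private elements of $Y$, so it is wide. By (U3), $U\sm Y$ is tight.
\end{proof}

If every $U_D^\circ$ misses more than $3s$ elements of $E$, these sets give outcome~(a). Otherwise, by Claim~\ref{clm:core}, the bead graph is connected and the beads cover all but at most $3s$ elements.

In that case we associate a layering with each bead $A$. Let $U_i$ be the union of the beads at distance at most $i$ from $A$. This set is tight. For each bead $Y$ at distance $i+1$, the set $U_i\cup Y$ is tight too, and it arises from $U_i$ by adding at most $2t$ elements. By Lemma~\ref{lem:few}(i),
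\[
|U_{i+1}\sm U_i|\leq2t\,g_{2t}.
\]
Take as layers $U_0,\ U_1\sm U_0,\ U_2\sm U_1,\dots$, followed by the uncovered elements, and omit the empty layers. The layerings obtained from all the beads give outcome~(c). For $b$ we take the maximum of $2^{2t}g_{2t}$ over the possible values of $j$.

\subsection{Invariance and running time}

The number $j$, the number $r$, the clones and their groups, the family of Claim~\ref{clm:nobead}, and the bead graph were all defined from $\lambda$ and the twin relation, without any choice. So the outcome is invariant. Its correctness used only (S1), (S2), and Lemma~\ref{lem:twins} about twins.

The port graph can be built in time $O(n^3)$ and has bounded rank-width. On it, $\lambda(X)\leq j$ is expressed by forbidding an invertible submatrix with $j+1$ rows. For sets of bounded size, being twins is expressed by quantifying over their boundedly many parts and ports. All thresholds depend only on $k$. Hence Lemma~\ref{lem:mso} determines $j$, finds the least crowded $r\leq2t$ if there is one, and decides whether beads exist.

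According to the case, we then list the clones, the members of $\cX$, or the beads. Each of these families is MSO-definable. By Claims~\ref{clm:disjoint}, \ref{clm:nobead}, and~\ref{clm:private}, it has at most $b|E|$ members in the case where we list it. The listing therefore takes time $f(k)\,n^3$. So does grouping the clones, or running a breadth-first search from every bead. This completes the proof of Lemma~\ref{lem:red}.\qed

\section{From invariant reductions to canonical forms}\label{sec:canon}

\subsection{The decomposition tree}

Let $x$ be an inner node with set of branches $E$, and let $X\subseteq E$ have both sides of size at least~2. \emph{Splitting $x$ along $X$} replaces it by two adjacent nodes, one inheriting the branches in $X$ and the other inheriting the rest. Their partitions are $E/(E\sm X)$ and $E/X$. The partitions at the other nodes do not change.

We can likewise split along a family of pairwise nested or disjoint sets. We ignore the sets with an empty side and those whose cut is already displayed. A tree without nodes of degree~2 is determined by the cuts it displays, so the result does not depend on the order of the splits.

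\begin{proof}[Proof of Theorem~\ref{thm:tree}]
Start with the star whose leaves are the vertices of $G$. We maintain that all displayed cuts have rank at most $k$, and that every inner node not yet equipped has at most $N$ branches or has branch-width at most $k$.

Take such a node $x$. If it has at most $N$ branches, equip it with the trivial frame, which has at most $N2^k$ classes. Otherwise apply Lemma~\ref{lem:red}.
\begin{itemize}
\item In outcome~(a), split $x$ along $\cX$. The resulting nodes have branch-width at most $k$.
\item In outcome~(b), split $x$ along all the twins and along the union of each group. Each group yields a node whose branches are its twins, together with the set of remaining vertices if there are any. Equip this node with the frame of Lemma~\ref{lem:frame}. Every other resulting node has at most $N$ branches or has branch-width at most $k$.
\item In outcome~(c), equip $x$ with the layerings.
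\end{itemize}
Each step equips a node or increases the number of inner nodes, which never exceeds $n-2$. So there are $O(n)$ steps, each taking time $f(k)\,n^3$. The treatment of a node depends invariantly on $G$ and its partition, and leaves the other partitions unchanged. Hence the result is independent of the order of the steps, and it is invariant. We may take $c(k)=\max(N2^k,b)$.
\end{proof}

\subsection{Dynamic programming}

Put $c=c(k)$ and $q=2^{2k}+c2^k$. A \emph{labeling} of $X\subseteq V(G)$ is a map $\alpha:X\to[q]$ that is constant on each port of $X$. If $\rho(X)\leq2k$, there are at most $q^q$ labelings.

Given a labeling $\alpha$ and a linear order on $X$, their \emph{word} consists of the size of $X$, the colors and labels of the vertices in that order, and the adjacency matrix of $G[X]$ in that order. A \emph{table} for $X$ assigns a linear order, and thus a word, to each labeling.

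Let $\phi:G\to G'$ be an isomorphism. Tables for $X$ and $\phi(X)$ \emph{agree under $\phi$} if, for every $\alpha$, they assign the same word to $\alpha$ and to $\alpha\circ\phi^{-1}$. The linear orders themselves need not correspond.

\begin{lemma}\label{lem:combine}
Tables for disjoint sets $Y_1,\dots,Y_p$, together with a frame with at most $q$ classes, can be combined into a table for their union in time $f(q)\,n^2$. If an isomorphism maps one such unordered collection and its frame to another, and the input tables agree under it, then the output tables agree under it.
\end{lemma}

\begin{proof}
Let $X$ be the union. By (F1) it has at most $q$ ports. Fix a labeling $\alpha$ of $X$, and try every injective numbering $\beta$ of the classes by elements of $[q]$. By (F2), $\beta$ induces a labeling of each $Y_i$, so the table for $Y_i$ provides an order and a word. Sort the $Y_i$ by these words, breaking ties arbitrarily, and concatenate their orders. Among all $\beta$, keep an order whose word for $\alpha$ is lexicographically least.

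For a fixed $\beta$, the word obtained for $\alpha$ is determined by three things: the multiset of words of the $Y_i$, the rule of (F3) expressed in the numbers $\beta$, and the value of $\alpha$ on each numbered class. The last is well defined by (F1). So the way ties are broken does not matter. An isomorphism as in the statement matches the numberings $\beta$ on the two sides and preserves all three things. Hence the least words are equal.

Ports can be found, and words of total length $O(n^2)$ can be sorted, in time $f(q)\,n^2$ by radix sort.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $n\geq3$. Compute the rank-width, let $k$ be its maximum with~1, and apply Theorem~\ref{thm:tree}.

\medskip\noindent\textbf{Description of the algorithm.}
Root the tree at one of its at most two centers, which are inner nodes. From the leaves upwards, we compute a table for the set $V_x$ of leaves below each node $x$. At a leaf there is only one order.

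If $x$ has a frame, restrict it to $V_x$ and combine the tables of the children by Lemma~\ref{lem:combine}.

If $x$ has layerings, treat each layering $(L_1,\dots,L_p)$ in turn. Let $X_i$ be the set of vertices of $V_x$ in the first $i$ layers. It is a set of cut-rank at most $k$ minus at most one branch, so $\rho(X_i)\leq2k$ by~\eqref{eq:pos}. Obtain a table for $X_i$ by combining the table for $X_{i-1}$ with those of the children in $L_i$, ignoring empty sets. For this we use the trivial frame, which has at most $q$ classes. We end with a table for $X_p=V_x$. For each labeling of $V_x$, keep an order with the least word over all layerings.

At the root, read off the word of the constant labeling~1. If the tree has two centers, run the algorithm for both and keep the lesser word. Output the colored graph on $[n]$ that this word describes.

\medskip\noindent\textbf{Correctness and running time.}
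The output is $G$ with its vertices in some order, so it is isomorphic to $G$. An isomorphism $G\to G'$ maps the tree, its centers, its frames, and its sets of layerings to those of $G'$. By induction and Lemma~\ref{lem:combine}, the tables at corresponding nodes agree under it. So the two outputs are equal.

A node of degree $d$ causes at most $cd^2$ applications of Lemma~\ref{lem:combine}. The degrees sum to $O(n)$, so the total time is $f(k)\,n^4$.
\end{proof}

\begin{corollary}\label{cor:binary}
For structures over a fixed signature of unary and binary relations, deciding isomorphism and computing generators of the automorphism group are fixed-parameter tractable in clique-width.
\end{corollary}

\begin{proof}
Let $R_1,\dots,R_p$ be the binary relations. Give each element $u$ new neighbors $u_i^+$ and $u_i^-$ for $i\in[p]$, and join $u_i^+$ to $v_i^-$ when $R_i(u,v)$ holds. Colors record the role of each vertex and the unary relations. This colored graph has the same isomorphisms as the structure. Each cut of a clique-width expression with $k$ labels yields a cut of rank at most $2pk$, so the graph has bounded rank-width. Now apply Theorem~\ref{thm:main}. Generators are found with polynomially many isomorphism tests on recolored copies~\cite{Mat}.
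\end{proof}

\section{Linear codes}\label{sec:codes}

Fix a finite field $\F$. A \emph{linear code} is a subspace $C\subseteq\F^V$, given by a generator matrix. An \emph{equivalence} between two codes is a bijection of the coordinates that maps one onto the other.

For $X\subseteq V$, let $C|_X$ be the projection of $C$ on $X$, and let $C_X$ be the space of codewords supported in $X$. The \emph{state space} of $X$ is $S(X)=C|_X/C_X$. The function $\lambda(X)=\dim S(X)$ is the connectivity function of the matroid of the generator matrix. Its branch-width is the \emph{branch-width} of $C$, and it can be computed in fixed-parameter time~\cite{HO}.

For a partition $E$ of $V$, let $C_E$ be the image of $C$ in $\bigoplus_{B\in E}S(B)$. Since $C_E\cong C/\bigoplus_{B\in E}C_B$, a union of parts has the same state space in $C_E$ as in $C$. Moreover:
\begin{itemize}
\item[$(*)$] a vector belongs to $C$ exactly when its restriction to each $B\in E$ lies in $C|_B$ and the tuple of their states lies in $C_E$.
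\end{itemize}

\begin{proof}[Proof of Theorem~\ref{thm:codes}]
Two binary matroids are isomorphic exactly when the row spaces of their matrices are equivalent. So it suffices to treat codes.

\medskip\noindent\textbf{The decomposition.}
A \emph{swap} of $P,Q\subseteq E$ is now an involution of $E$ that exchanges $P$ and $Q$ and fixes the other parts, together with a linear involution of $\bigoplus S(B)$. The latter must permute the summands accordingly, be the identity on the other summands, and preserve $C_E$. Properties (S1) and (S2) hold as before.

Choose a basis of each $S(B)$, and call the resulting coordinates the ports of $B$. Write a generator matrix of $C_E$ in the form $[\,\mathrm{Id}\mid A\,]$. The matrix $A$ defines a bipartite graph on the ports, with edge labels in $\F$. Color its two sides differently, and add the parts as before to obtain a port graph $H$. Then $\lambda(X)$ is the rank over $\F$ of the corresponding cut of $H$.

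The proof of Lemma~\ref{lem:twins} applies to $H$, with $|\F|^k$ in place of $2^k$. The automorphisms of $H$ that it finds are swaps in the new sense. The graph $H$ depends on choices, but the twin relation does not.

For sets of bounded size, being twins is definable on $H$. Indeed there are boundedly many candidate linear maps. Each changes a row of the generator matrix by a vector supported on the ports in $P\cup Q$. Whether this vector is a codeword is a first-order condition on boundedly many rows of $A$. Finally, the encoding in Corollary~\ref{cor:binary} turns $H$ into a colored graph of bounded rank-width, to which Lemma~\ref{lem:mso} applies.

Thus Lemma~\ref{lem:red} holds with time $f(k)\,n^{O(1)}$, and the splitting process yields an invariant tree. Each inner node has bounded degree, or has an invariant set of layerings, or is a \emph{twin node}. At a twin node, all branches but at most one are pairwise twins, and all unions of these twins have order at most $k$. Here we use that a swap of $P$ and $Q$ induces a swap of the two branches obtained by merging them.

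\medskip\noindent\textbf{Tables.}
A \emph{labeling} of $X\subseteq V$ is now a linear isomorphism $\alpha:S(X)\to\F^{\lambda(X)}$. If $\lambda(X)\leq2k$, there are at most $q=|\F|^{4k^2}$ of them. The \emph{word} of $\alpha$ and of an order on $X$ consists of $|X|$ and the reduced row echelon form of the space
\[
\{(w,\alpha(w+C_X)):w\in C|_X\}.
\]
Tables and their agreement are defined as before.

To combine tables for boundedly many disjoint sets $Y_i$ with union $X$, fix a labeling $\alpha$ of $X$. Try all labelings of the $Y_i$ and all ways of concatenating their orders, and keep the least word. By $(*)$, each word tried is determined by the words of the $Y_i$ and by the space of labeled states that codewords take on the $Y_i$ and on $X$. So combining preserves agreement. This handles nodes of bounded degree and nodes with layerings, as in the proof of Theorem~\ref{thm:main}.

\medskip\noindent\textbf{Twin nodes.}
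Let $B_1,\dots,B_m$ be the twins among the children. Write $B_i\sim B_h$ if $i=h$, or if some swap carries every labeling of $B_i$ to a labeling of $B_h$ with the same word. This can be tested by linear algebra. It is an equivalence relation, by conjugation of swaps.

Suppose that $B_i\sim B_h$ with $i\neq h$, and match their coordinates using the orders stored for two corresponding labelings. By $(*)$, exchanging the matched coordinates is an automorphism of $C$. It induces the given swap, so the two tables agree under it. It also acts trivially on the state space of any set containing $B_i\cup B_h$, because a state is determined by the coordinates outside the set. We may therefore combine the members of a $\sim$-class one at a time, in any order, and the resulting words do not depend on that order.

Call the set of words in the table of $B_i$ its \emph{key}. For each $i>1$, fix a swap of $B_1$ and $B_i$. Through it, the table of $B_i$ becomes a map from the labelings of $B_1$ to the key of $B_i$. Twins with equal maps are equivalent, again by conjugation. Hence at most $q^q$ classes share a key, and we combine these classes at once. We then combine the resulting sets one at a time, in increasing order of their keys. Last, we add the exceptional child if there is one. All these steps preserve agreement, and all the sets involved have order at most $k$.

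At the root we obtain the echelon form of $C$ under some order of its coordinates. As before, we take the lesser result over the centers of the tree. Two codes give the same result exactly when they are equivalent. We performed $f(k)\,n^2$ combinations and tests, each by linear algebra in time $f(k)\,n^{O(1)}$.
\end{proof}

Our function $f$ grows very quickly, since the thresholds $s_j$ come from iterating Ramsey's theorem. We do not know whether isomorphism of graphs of rank-width $k$ can be tested in time $2^{k^{O(1)}}n^{O(1)}$, as it can for tree-width~\cite{LPPS1}. It would also be interesting to know whether a decomposition as in Theorem~\ref{thm:tree} can be found in almost linear time when a contraction sequence is given.

\end{document}
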